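\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,times}

\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{definition}{Definition}[section]

\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Reset{\textsc{Reset}}
\def\JoinEdge{\textsc{Join}}

\begin{document}

\title{On branching Markov chains and local algorithms on regular trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which branching Markov chains on the $d$-regular tree can be produced by randomized local algorithms. Backhausz and Szegedy proved that a chain satisfying Dobrushin's condition is a factor of i.i.d., and left open whether uniqueness of the Gibbs measure is enough. We show that it is, for every finite state space, including hard constraints and the critical case. Beyond uniqueness, a chain is a factor of i.i.d.\ if its Birkhoff contraction coefficient is less than $1/\sqrt{d-1}$, and this constant is optimal. Finally, using entropy inequalities, we prove that every non-reconstructible chain is a weak limit of factor of i.i.d.\ processes. It follows that $d$-regular graphs of large girth have independence ratio at least $(\log d+(1-o(1))\log\log d)/d$.
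\end{abstract}

\section{Introduction}

By a theorem of Friedman and Ornstein \cite{FO}, every mixing finite-state Markov chain indexed by $\mathbb Z$ is isomorphic to an i.i.d.\ process. On the $d$-regular tree $T_d$ with $d\geq3$, mixing is far from enough. It is not known which Markov chains can be computed from independent labels by a rule that treats all vertices alike. Such rules can be run on finite $d$-regular graphs of large girth, so this is also a question about the power of local algorithms.

Our aim is to give sufficient conditions that apply to arbitrary chains. Let $Q$ be a transition matrix on a finite set $S$ of colors, reversible with respect to a positive distribution $\pi$. The \emph{branching Markov chain} $\nu_Q$ is the law of the following random coloring $X$ of $T_d$. The root $o$ gets a $\pi$-random color, and every other vertex gets its color from its parent by an independent step of $Q$.

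\begin{definition}
Let $L_n$ be the sphere of radius $n$ around $o$, and let
\[\Delta_n(x)=\max_{a\in S}\big|\P(X_o=a\mid X_{L_n}=x)-\pi(a)\big|.\]
We say that $Q$ is \emph{non-reconstructible} if $\E\Delta_n(X_{L_n})\to0$. We say that $Q$ has \emph{uniqueness} if $\max_x\Delta_n(x)\to0$, where $x$ runs through the colorings of positive probability.
\end{definition}

The first property is equivalent to tail triviality of $\nu_Q$. The second means that $\nu_Q$ is the only Gibbs measure of its specification \cite{Georgii}.

Backhausz and Szegedy \cite{BS} proved that $\nu_Q$ is a factor of i.i.d.\ if its Dobrushin coefficient is less than $1/d$. This condition implies uniqueness, and they left open whether uniqueness itself suffices. That implication is known for monotone systems \cite{HJL,HS}, and there are analogous results under spatial mixing on $\mathbb Z^d$ \cite{Spinka}. Beyond uniqueness, most attention has gone to the Ising model, where $Q$ has a single nontrivial eigenvalue $\vartheta$. Sly showed that it is not a factor of i.i.d.\ for $\vartheta>1/\sqrt{d-1}$ (see \cite{Lyons}). Nam, Sly and Zhang \cite{NSZ} constructed a factor for $0\leq\vartheta\leq c/\sqrt{d-1}$ and large $d$. A recent preprint of OpenAI \cite{OAIsing} covers the whole range $0\leq\vartheta\leq1/\sqrt{d-1}$, which is the non-reconstruction range of this model.

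\medskip

The paper is organized in the following way. Section \ref{sec:inv} collects the known facts that we use. In Section \ref{sec:uniq} we prove that \emph{uniqueness implies that $\nu_Q$ is a factor of i.i.d.} (Theorem \ref{thm:uniq}), which answers the question of \cite{BS}. For proper $q$-colorings, for example, the condition $q>2d$ improves to $q\geq d+1$, by \cite{Jonasson}. In Section \ref{sec:beyond} we extend the Ising result, apart from its critical point, to all state spaces (Theorem \ref{thm:birk}). In Section \ref{sec:ent} we prove that \emph{every non-reconstructible chain is a weak limit of factor of i.i.d.\ processes} (Theorem \ref{thm:local}), and we apply this to large girth graphs. The reconstruction threshold has long been expected to be algorithmically attainable. For colorings of Erd\H os--R\'enyi graphs, see the recent sampling result of Galanis and Zhang \cite{GZ}.

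A weak limit of factors need not be a factor \cite{Lyons}. Our results therefore stop short of the following common strengthening, which is the Markov case of a problem in \cite{Lyons}.

\begin{question}
Is every non-reconstructible branching Markov chain a factor of i.i.d.?
\end{question}

\section{Invariant processes}\label{sec:inv}

Throughout, $d\geq3$ and $b=d-1$. We write $B_r$ for the ball of radius $r$ around $o$, $H$ for entropy and $D(\cdot\|\cdot)$ for relative entropy. Let $I_d(S)$ be the compact space of ${\rm Aut}(T_d)$ invariant probability measures on $S^{V(T_d)}$. The marginals of $\mu\in I_d(S)$ on a vertex and on a directed edge are $\mu_o$ and $\mu_e$. Let $\mathbb G_n$ be the uniform random $d$-regular graph on $n$ vertices, with $n$ even. Constants $C$ may change from line to line.

\medskip

\noindent{\bf Factor of i.i.d.\ processes:}~Put independent uniform labels on the vertices. Apply at every vertex the same measurable rule, which is invariant under root-preserving automorphisms. The result is a factor of i.i.d. It is a \emph{block factor} if the rule has finite radius. Independent labels on the edges can be obtained as a factor, so we use them freely.

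\medskip

\noindent{\bf Local processes:}~As in \cite{BS}, a process is \emph{local} if it is a weak limit of factor of i.i.d.\ processes, or equivalently of block factors. A finite-valued factor of a local process is local, because its rule can be approximated in measure by rules of finite radius.

\begin{fact}[{\cite[Theorem 3 and its proof]{BS}; see also \cite{Bowen}}]\label{fact:count}
Let $\Sigma(\mu)=\frac d2H(\mu_e)-bH(\mu_o)$. Consider the colorings of $\mathbb G_n$ whose distribution on a random directed edge is $\varepsilon$-close to $\mu_e$. Their expected number is at most $e^{n(\Sigma(\mu)+o(1))}$, as $n\to\infty$ and then $\varepsilon\to0$. Every local process satisfies $\Sigma(\mu)\geq0$.
\end{fact}

\begin{fact}[{\cite[Theorem 1.1]{BGHV}}]\label{fact:corr}
Restrict a factor of i.i.d.\ process to two connected sets at distance $k\geq1$. Square integrable functions of the two restrictions have correlation at most $kb^{1-k/2}$ in absolute value.
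\end{fact}

Fact \ref{fact:corr} extends to local processes, since it is enough to check it for functions of finitely many vertices.

\medskip

\noindent{\bf Branching Markov chains:}~The function $\psi(a,a')=Q(a,a')/\pi(a')$ is symmetric. On a forest $F$, let $\nu_F$ be the law of independent chains on the components. If $F$ is finite, then
\[\nu_F(x)=\prod_v\pi(x_v)\prod_{uv\in E(F)}\psi(x_u,x_v).\]
Let $\mathcal H$ be the space of real functions on $S$ modulo constants. On $\mathcal H$ we use two norms: the standard deviation $|h|$ under $\pi$, and the oscillation $[h]=\max h-\min h$. The matrix $Q$ is self-adjoint on $(\mathcal H,|\cdot|)$, and we denote its norm there by $\varrho$.

\begin{fact}[Kesten--Stigum bound, \cite{KS,MP}]\label{fact:KS}
If $Q$ is non-reconstructible, then $b\varrho^2\leq1$.
\end{fact}

\noindent{\bf Messages:}~Define $\varphi:\mathcal H\to\mathcal H$ by $\varphi(h)=\log(Qe^h)$. Reweight the chain on a finite rooted tree by $\exp\sum_vy_v(x_v)$. Then the law of the color of the root $r$ is proportional to $\pi e^{h_r}$, where the \emph{messages} $h_v$ satisfy
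\begin{equation}\label{eq:bp}
h_v=y_v+\sum_{w\text{ child of }v}\varphi(h_w).
\end{equation}
The map $\varphi$ has bounded first and second derivatives, and $\varphi(h)=Qh+O(|h|^2)$. If $Q$ is positive, Birkhoff's theorem \cite{Birkhoff} states that
\begin{equation}\label{eq:birk}
[\varphi(h)-\varphi(h')]\leq\tau[h-h'],\qquad
\tau=\tau(Q)=\tanh\Big(\frac14\max\log\frac{Q(a,c)Q(a',c')}{Q(a,c')Q(a',c)}\Big)<1.
\end{equation}

\section{Uniqueness and factor of i.i.d.\ processes}\label{sec:uniq}

\begin{theorem}\label{thm:uniq}
If $Q$ has uniqueness on $T_d$, then $\nu_Q$ is a factor of i.i.d.
\end{theorem}

We start from independent colors and insert the edges in random order, repairing the coloring exactly after each insertion. Sampling by edge insertion was used on finite random graphs by Efthymiou \cite{Eft}. Our recursion over blocks is related to the arguments of Martinelli, Sinclair and Weitz \cite{MSW}. We assume uniqueness throughout this section.

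\subsection{The influence of the boundary}

A \emph{branch} is a finite rooted tree in which every vertex has at most $b$ children. A coloring of a set of vertices is \emph{admissible} if it has positive probability. Given an admissible coloring of level $n$ of a branch, the law of the root is an average of the conditional laws in the definition of $\Delta_n$. Hence it tends to $\pi$, uniformly in the branch and in the coloring.

\begin{lemma}\label{lem:rho}
We have $\varrho\leq1/b$.
\end{lemma}

\begin{proof}
Put the field $h$ on level $n$ of the full $b$-ary tree. The message at the root is the $n$th iterate of $b\varphi$ at $h$. The reweighted law of the root is a mixture of its laws under admissible colorings of level $n$. So these iterates tend to $0$ uniformly in $h$, and $0$ is a Lyapunov stable fixed point of $b\varphi$. The derivative $bQ$ therefore has no eigenvalue of modulus greater than $1$.
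\end{proof}

For an admissible coloring $x$ of level $R$, define $h_v(x)\in\mathcal H$ as follows: in the subtree of $v$ taken alone, the law of $X_v$ given $x$ is proportional to $\pi e^{h_v(x)}$. This makes sense when $v$ is far enough above level $R$.

\begin{lemma}\label{lem:infl}
Let $\theta>\varrho$. There are a constant $C$ and positive numbers $\eta_j\to0$ such that the following hold for all large $R$, every branch with root $r$, and all admissible colorings $x,x'$ of level $R$.
\begin{itemize}
\item[(a)] $|h_r(x)|\leq\eta_R$.
\item[(b)] $|h_r(x)-h_r(x')|\leq C\theta^R\,\#\{v:x_v\neq x'_v\}$.
\item[(c)] If $x$ and $x'$ differ only in the subtree of one vertex of depth $k$, then $|h_r(x)-h_r(x')|\leq C\theta^k\eta_{R-k}$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $r_0$ and $\eta_j\to0$ such that $|h_v|\leq\eta_j$ whenever $v$ is $j\geq r_0$ levels above level $R$. This gives (a). Increase $r_0$ so that $\varphi$ is $\theta$-Lipschitz on a ball containing all these messages, and put $\eta_j=1$ for $j<r_0$. For $k\leq R-r_0$, recursion \eqref{eq:bp} gives
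\[|h_r(x)-h_r(x')|\leq\theta^k\sum_{v\text{ of depth }k}|h_v(x)-h_v(x')|.\]
Each term is at most $2\eta_{R-k}$, and it vanishes if $x=x'$ below $v$. This proves (c) for $k\leq R-r_0$. Taking $k=R-r_0$ gives (b) and the rest of (c).
\end{proof}

\subsection{Changing the color of a vertex}\label{sec:reset}

Fix a branch $A$. Let $P$ be $\nu_A$, possibly conditioned on an admissible coloring of one level, which we call \emph{pinned}. Let $P^{w,a}$ be the law under $P$ of the subtree of $w$, given $X_w=a$. We only consider colors of positive probability.

We define recursively a randomized procedure $\Reset(w,a')$ that turns a sample of $P^{w,a}$ into a sample of $P^{w,a'}$. It has a large parameter $R$, and depths are measured from $w$. If there is a pinned level of depth at most $R$, we simply resample everything above it. Otherwise let
\[\rho(x)=\exp\big(h_w(x)(a')-h_w(x)(a)\big),\]
where $x$ is the coloring at depth $R$. By Bayes' rule and the Markov property, the density of $P^{w,a'}$ with respect to $P^{w,a}$ on the colors of depth at least $R$ is proportional to $\rho$. By Lemma \ref{lem:infl}(a) we may assume that $1/2\leq\rho\leq2$.

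For each $v$ of depth $1,\dots,R$, fix a number $c_v\in(0,1]$ that is at least twice the largest change of $\rho$ caused by an admissible recoloring of the subtree of $v$. The procedure has two steps.

\medskip

\noindent{\bf Tilting.} List these vertices as $v_1,v_2,\dots$ by increasing depth. Let $M_i$ be the conditional expectation of $\rho$ under $P^{w,a}$, given the colors of $v_1,\dots,v_i$. We pass successively from the law $M_{i-1}P^{w,a}/M_0$ to the law $M_iP^{w,a}/M_0$.

These two laws agree on $v_1,\dots,v_{i-1}$. Given those colors, the subtree of $v=v_i$ is independent of the rest under both, and the only difference is that the law $p$ of $X_v$ is replaced by $p'=pM_i/M_{i-1}$. We have $|M_i-M_{i-1}|\leq c_v/2$ and $M_{i-1}\geq1/2$. Hence $p'=(1-c_v)p+c_vp''$ for a probability distribution $p''$. We toss a coin with success probability $c_v$. On success we draw $a''$ from $p''$ and call $\Reset(v,a'')$.

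\medskip

\noindent{\bf Resampling.} The colors of depth at least $R$ now have the right law. Give $w$ the color $a'$, and resample depths $1,\dots,R-1$ from their conditional law.

\medskip

Note that the coins do not depend on the coloring. Apart from its recursive calls, the procedure reads and changes only vertices of depth at most $R$.

\subsection{The cost of inserting an edge}

Let $A$ and $A'$ be branches with roots $u$ and $v$, and let $A+A'$ be the tree obtained by adding the edge $uv$. Its level $N$ is the union of level $N$ of $A$ and level $N$ of $A'$. Condition on a coloring $x$ of this level. Let $W(x)$ be the least expected number of disagreements above level $N$ in a coupling of the two conditional laws coming from $\nu_A\otimes\nu_{A'}$ and $\nu_{A+A'}$. The next lemma is what allows us to treat the critical case $\varrho=1/b$.

\begin{lemma}\label{lem:cost}
There is a constant $C_0=C_0(Q,d)$ such that the mean of $W$ under $\nu_{A+A'}$ is at most $C_0$, for all $A$, $A'$ and $N$.
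\end{lemma}

\begin{proof}
Let $\theta=b^{-7/8}$ and $\kappa=b^{1/4}$. Then $\theta>\varrho$ by Lemma \ref{lem:rho}. By Lemma \ref{lem:infl}(c) we can run \Reset{} with $c_v=C\theta^k\eta_{R-k}$ at depth $k$. Since $b\theta<\kappa$, we can fix $R$ such that
\[\sum_{k=1}^RC(b\theta/\kappa)^k\eta_{R-k}\leq1/2.\]
Suppose that level $n$ is pinned or empty. By induction on $n$, \Reset{} at the root changes at most $2|B_R|\kappa^n$ colors in expectation. So if $f$ is $1$-Lipschitz for the Hamming distance, then
\begin{equation}\label{eq:onesided}
\Big|\int f\,dP^{r,a}-\int f\,dP^{r,a'}\Big|\leq C\kappa^n.
\end{equation}

From now on, expectations refer to $\nu_A\otimes\nu_{A'}$. Let $g$ be a normalized eigenfunction of $Q$ with mean zero. Let $g_n$ be the conditional expectation of $g(X_u)$ given level $n$ of $A$, and define $g'_n$ in the same way on $A'$. By Lemma \ref{lem:infl}(b), $g_n$ is $C\theta^n$-Lipschitz on admissible colorings. Cut $A$ below level $n$ and reveal its colors by increasing depth. By \eqref{eq:onesided}, a vertex of depth $k$ changes the conditional mean of $g_n$ by at most $C\theta^n\kappa^{n-k}$. Hence
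\begin{equation}\label{eq:gn}
\E g_n^2\leq C\theta^{2n}\sum_{k=0}^nb^k\kappa^{2(n-k)}\leq Cb^{-3n/4},
\end{equation}
and the same holds for $g'_n$.

Let $\rho_N$ be the conditional expectation of $\psi(X_u,X_v)$ given level $N$. By Kantorovich duality, the mean of $W$ under $\nu_{A+A'}$ equals $\E[f\cdot(\psi(X_u,X_v)-\rho_N)]$. Here $f$ is a function of levels $0,\dots,N$ that is $1$-Lipschitz in levels $0,\dots,N-1$. By the spectral decomposition of $\psi-1$, it suffices to bound $\E[f\cdot(g_0g'_0-g_Ng'_N)]$. This is the sum over $n<N$ of
\[\E[f\cdot(g_n-g_{n+1})g'_n]+\E[f\cdot g_{n+1}(g'_n-g'_{n+1})].\]
Fix the coloring of $A'$, and let $m\leq N$. The mean of $f\cdot(g_0-g_m)$ is the expected covariance of $f$ and $g(X_u)$ given the levels $m,m+1,\dots$ of $A$. By \eqref{eq:onesided} it is $O(\kappa^m)$. Thus the first term above is at most $C\kappa^n\E|g'_n|\leq Cb^{-n/8}$ in absolute value, by \eqref{eq:gn}. The second term is bounded in the same way, and the series converges.
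\end{proof}

\subsection{Inserting infinitely many edges}

We say that a spanning subforest of $T_d$ has \emph{growth} $(C_1,\beta)$, where $C_1,\beta\geq1$, if every vertex has at most $C_1\beta^k$ vertices at distance $k$ in its component, for all $k$.

\begin{proposition}\label{prop:stage}
Let $F\subseteq F'$ be spanning subforests of $T_d$ that are factors of an i.i.d.\ labelling $\omega$. Suppose that $F'$ has growth $(C_1,\beta)$ with $\beta\varrho<1$. Let $X$ be a factor of $\omega$ and further labels, whose law given $\omega$ is $\nu_F$. With additional labels one can construct a factor $X'$ whose law given $\omega$ is $\nu_{F'}$, such that
\[\P(X_o\neq X'_o)\leq\tfrac d2(C_0+1)\,\P(e\in F'\setminus F)\]
for any fixed edge $e$.
\end{proposition}

\begin{proof}
Condition on $\omega$, and fix $\theta>\varrho$ with $\beta\theta<1$. By Lemma \ref{lem:infl}(b), on every branch contained in $F'$ we can run \Reset{} with $c_v=\varepsilon\beta^{-k}$ at depth $k$, where $\varepsilon=C(\beta\theta)^R$. Fix $R$ such that $C_1R\varepsilon\leq1/2$. Then a call, together with its recursive calls, changes at most $2|B_R|$ colors in expectation.

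We next define a procedure $\JoinEdge(uv)$ that turns $\nu_A\otimes\nu_{A'}$ into $\nu_{A+A'}$. First perform the tilting step for the function $\rho_N$, listing the vertices of depth $0,\dots,N$. This function is smooth in $(h_u,h_v)$ and equals $1$ at $(0,0)$. So for large $N$ it lies in $[1/2,2]$, and we can use coins of probability $\varepsilon'\beta^{-k}$, where $\varepsilon'=C(\beta\theta)^N$. Fix $N$ so large that this step changes at most one color in expectation. Now the levels $N,N+1,\dots$ have the right law, while the conditional law of the levels above them is unchanged. Correct these upper levels by the optimal coupling of Lemma \ref{lem:cost}. In total, \JoinEdge{} changes at most $C_0+1$ colors in expectation. All choices of orderings and couplings are made using the relative order of extra independent labels.

Give the edges of $F'\setminus F$ independent uniform times in $[0,1]$, and insert each edge at its time by \JoinEdge. We show that this is well defined on the infinite tree.

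Toss the coins in advance, as though all of $F'$ were present. There is an independent coin for every sequence $(e,w_0,\dots,w_j)$ in which $w_0$ is at most $N$ levels below $e$ and each $w_{i+1}$ is between $1$ and $R$ levels below $w_i$. Call the sequence \emph{active} if the coins of all its initial segments, including itself, succeed. Let $Z_e$ be the set of vertices that are within distance $N$ of $e$, or within distance $R$ of the end of an active sequence starting at $e$. The sets $Z_e$ are independent of each other and of the times. Whatever the current forest and coloring are, $\JoinEdge(e)$ reads and changes only $Z_e$.

If $w_j$ has depth $\ell$, the sequence is active with probability $\varepsilon'\varepsilon^j\beta^{-\ell}$. There are at most $(N+1)R^j$ choices for the step lengths. Given these and either $e$ or $w_j$, there are at most $C\beta^\ell$ sequences. So the expected number of active sequences with $j$ steps that start at a given edge, or end at a given vertex, is at most $C2^{-j}$. Given that one such sequence is active, the mean of $|Z_e|$ is at most $C(j+1)$. Therefore
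\[C_2:=\sup_y\sum_e\E\big[|Z_e|;\,y\in Z_e\big]<\infty.\]
Consider chains $e_1,\dots,e_n$ with decreasing times, $o\in Z_{e_1}$ and $Z_{e_i}\cap Z_{e_{i+1}}\neq\emptyset$. Their expected number is at most $C_2^n/n!$, which is summable. Thus only finitely many insertions are relevant to the final color of $o$. Performing them in order defines the factor $X'$.

If we run the same process inside $B_m$, the output has law $\nu_{F'\cap B_m}$. It agrees with $X'$ at any given vertex for all large $m$, so $X'$ has law $\nu_{F'}$. By Fatou's lemma, each insertion still changes at most $C_0+1$ colors in expectation. The mass transport principle gives the stated bound.
\end{proof}

\subsection{Proof of Theorem \ref{thm:uniq}}

Let $M_0=E(T_d)$. Let $M_k$ be a maximal subset of $M_{k-1}$ with pairwise distances greater than $k$, chosen greedily in the order of fresh labels. These sets are factors of one labelling $\omega$, and $\P(e\in M_k)\to0$. By maximality, every vertex is within some deterministic distance $\ell_k$ of $M_k$. So every full $b$-ary subtree contains an edge of $M_k$ within depth $L=2\ell_k+2$. It follows that $F_k=T_d\setminus M_k$ has growth $(C_1,\beta)$ with $\beta=(b^L-1)^{1/L}<b$ and some $C_1$ depending on $k$. By Lemma \ref{lem:rho} we have $\beta\varrho<1$.

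Let $X^0$ be i.i.d.\ with law $\pi$. Obtain $X^k$ from $X^{k-1}$ by Proposition \ref{prop:stage}, applied to $F_{k-1}\subseteq F_k$. Since $C_0$ does not depend on $k$,
\[\sum_k\P(X^k_o\neq X^{k-1}_o)\leq\tfrac d2(C_0+1).\]
Hence the color of every vertex stabilizes almost surely, and the limit is a factor of i.i.d. Its law is $\nu_Q$, because $F_k$ increases to $T_d$. \hfill$\square$

\section{Factor of i.i.d.\ processes beyond uniqueness}\label{sec:beyond}

\begin{theorem}\label{thm:birk}
If $Q$ is positive and $\tau(Q)<1/\sqrt{d-1}$, then $\nu_Q$ is a factor of i.i.d.
\end{theorem}

For the Ising model $\tau=|\vartheta|$, so the constant cannot be increased. The coefficient $\tau$ depends only on the edge interaction. Thus the theorem applies to every invariant Markov chain solution of the model, in any external field. For the Potts model with weight $e^J$ on monochromatic edges, the condition is $\tanh(|J|/2)<1/\sqrt{d-1}$ for any number of colors.

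We use the Gaussian observations of \cite{NSZ}. As in \cite{OAIsing}, we show that their innovations determine the colors, but we do this by the Efron--Stein inequality.

\begin{proof}
Identify $S$ with the standard basis of $\mathbb R^S$. Let $X\sim\nu_Q$ and $Y_v(t)=tX_v+\xi_v(t)$, where the $\xi_v$ are independent standard Brownian motions in $\mathbb R^S$. Let $\Lambda$ be a ball around $o$. Given the paths $Y_v$, $v\in\Lambda$, up to time $t$, the law of $X_\Lambda$ is $\nu_\Lambda$ reweighted by the fields $y_v=Y_v(t)$. Let $m^\Lambda_v(y)$ be the mean of $X_v$ under the fields $y$. By \eqref{eq:bp} and \eqref{eq:birk},
\begin{equation}\label{eq:lip}
\|m_v^\Lambda(y)-m_v^\Lambda(y')\|\leq\sum_wK(v,w)\|y_w-y'_w\|,\qquad K(v,w)=C\tau^{{\rm dist}(v,w)}.
\end{equation}
The operator on $\ell^2(T_d)$ that sums over the vertices at distance $k$ has norm at most $(k+1)b^{k/2}$. This follows from the Schur test, with weights that are multiplied by $b^{-1/2}$ at each step away from a fixed end. Since $\tau\sqrt b<1$, the operator $K$ is bounded on $\ell^2(T_d)$.

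By L\'evy's characterization, the innovations
\[W_v^\Lambda(t)=Y_v(t)-\int_0^tm^\Lambda_v(Y(s))\,ds\qquad(v\in\Lambda)\]
are independent standard Brownian motions. As $\Lambda$ grows, $m_v^\Lambda(Y(s))$ converges to the conditional mean of $X_v$ given all observations up to time $s$. So $W_v^\Lambda$ converges to some $W_v$ in mean square, for the uniform norm on bounded intervals. The $W_v$ are independent Brownian motions, and the law of $(X,W)$ is invariant.

Fix $t$. The last display is a Lipschitz integral equation for $Y_\Lambda$. Hence $Y_o(t)=G^\Lambda(W^\Lambda)$ for a map $G^\Lambda$ defined on all continuous inputs. By \eqref{eq:lip} and Gronwall's inequality,
\[\|G^\Lambda(w)-G^\Lambda(w')\|\leq\sum_va_v\sup_{s\leq t}\|w_v(s)-w'_v(s)\|,\qquad a_v=e^{tK}(o,v),\]
and $\sum_va_v^2<\infty$. Let $G^{\Lambda,R}$ be obtained from $G^\Lambda$ by averaging over the inputs outside $B_R$. The Efron--Stein inequality gives
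\[\E\|Y_o(t)-G^{\Lambda,R}(W^\Lambda)\|^2\leq Ct\sum_{v\notin B_R}a_v^2.\]
For fixed $R$, the maps $G^{\Lambda,R}$ are uniformly Lipschitz in finitely many inputs. So replacing $W^\Lambda$ by $W$ causes an error that tends to $0$ as $\Lambda$ grows. Letting $R\to\infty$, we see that $Y_o(t)$ is a measurable function of $W$. Therefore so is $X_o=\lim_{t\to\infty}Y_o(t)/t$.

By the invariance of $(X,W)$, this function is almost surely unchanged if we average it over the compact stabilizer of $o$, and the same rule gives the color of every other vertex.
\end{proof}

\section{Entropy inequalities and non-reconstruction}\label{sec:ent}

A block factor can be run on $\mathbb G_n$, giving a fixed color to the vertices whose relevant neighborhood is not a tree. If $X$ is the output, we call $\liminf H(X\mid\mathbb G_n)/n$ the \emph{entropy rate} of the rule.

\begin{theorem}\label{thm:local}
If $Q$ is non-reconstructible on $T_d$, then $\nu_Q$ is a local process. Moreover, it is a weak limit of block factors whose entropy rates tend to $\Sigma(\nu_Q)$, the largest possible value.
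\end{theorem}

We raise the interaction slowly and follow a local minimum of a free energy over the set of local processes. Such a minimum is a Gibbs measure. The main step is to show that no local Gibbs measure other than the Markov chain can occur as a nearby minimum.

Let $Q_t(a,a')=tQ(a,a')+(1-t)\pi(a')$. Its edge weight is $\psi_t=1-t+t\psi$, and we write $\nu^t=\nu_{Q_t}$. The process $\nu^t$ is the average of $\nu_F$ over Bernoulli$(t)$ bond percolation $F$. Given $F$, the sphere $L_n$ tells us about $X_o$ only through its part in the component of $o$. By convexity, $\E\Delta_n$ for $Q_t$ is at most $\E\Delta_n$ for $Q$.

Fix $t_1<1$ and let $t\in[0,t_1]$. Constants $C$ now depend only on $d$, $Q$ and $t_1$. We have $\psi_t\geq1-t_1$, so $\tau(Q_t)\leq\tau_1$ for some $\tau_1<1$. By Fact \ref{fact:KS}, the norm of $Q_t$ on $\mathcal H$ is at most $t_1/\sqrt b$.

\subsection{The free energy of a local process}

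Consider the pairs $(\mu,s)$ in which $\mu$ is the law of a block factor with entropy rate at least $s$. Let $\mathcal A\subseteq I_d(S)\times\mathbb R$ be the closure of the set of these pairs. The edge statistics of a block factor on $\mathbb G_n$ converge in probability to $\mu_e$. So Fact \ref{fact:count} and Jensen's inequality give $s\leq\Sigma(\mu)$ on $\mathcal A$. Hence
\[\mathcal F_t(\mu,s)=\Sigma(\mu)-s+\tfrac d2D(\mu_e\|\nu^t_e)\]
is nonnegative on $\mathcal A$. It is continuous in $(t,\mu,s)$, and its sublevel sets in $[0,t_1]\times\mathcal A$ are compact. Expanding the definition, with $u$ a neighbor of $o$, we get
\begin{equation}\label{eq:free}
\mathcal F_t(\mu,s)=-s-\E_\mu\log\pi(X_o)-\tfrac d2\E_\mu\log\psi_t(X_o,X_u)+bD(\mu_o\|\pi).
\end{equation}

\begin{definition}
Let $\mu_o>0$ and $\zeta=-b\log(\mu_o/\pi)$. We call $\mu$ \emph{$t$-balanced} if the law of $X_o$ given all other colors is
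\[\gamma(a\mid X)\propto\pi(a)e^{\zeta(a)}\prod_{u\sim o}\psi_t(a,X_u).\]
\end{definition}

The next lemma is a version of Holley's free energy argument \cite{Holley}, which Shriver \cite{Shriver} extended to sofic groups.

\begin{lemma}\label{lem:gibbs}
If $(\mu,s)$ is a local minimum of $\mathcal F_t$ on $\mathcal A$ and $\mu_o>0$, then $\mu$ is $t$-balanced.
\end{lemma}

\begin{proof}
Fix the kernel $\gamma$ and $r\geq2$. For any small $p>0$ there is a block factor set $U$ of density $p$ whose points are more than $r$ apart: take the local maxima of fresh labels and thin them. Resample the colors on $U$ independently from $\gamma$. This turns $X$ into $X'$ and $\mu$ into $\mu'$.

On a fixed finite graph, the sets $B_r(v)\setminus v$ with $v\in U$ avoid $U$. Hence
\begin{align*}
H(X)&\leq H(X_{U^c}\mid U)+\sum_v\P(v\in U)H(X_v\mid X_{B_r(v)\setminus v}),\\
H(X')&\geq H(X'\mid U)=H(X_{U^c}\mid U)+\sum_v\P(v\in U)\,\E H(\gamma_v),
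\end{align*}
where $\gamma_v$ is the resampling distribution at $v$. Put
\[s'=s+p\big(\E_\mu H(\gamma(\cdot\mid X))-H_\mu(X_o\mid X_{B_r\setminus o})\big).\]
The two inequalities show that the map $(\mu,s)\mapsto(\mu',s')$ preserves the pairs coming from block factors. It is continuous, so it preserves $\mathcal A$.

The last term of \eqref{eq:free} changes by $\E_\mu\zeta(X_o)-\E_{\mu'}\zeta(X_o)+O(p^2)$. No edge has both endpoints in $U$. So the last three terms together change by
\[p\big(\E_\mu H(\gamma(\cdot\mid X))+\E_\mu\log\gamma(X_o\mid X)\big)+O(p^2).\]
Consequently
\[\mathcal F_t(\mu',s')-\mathcal F_t(\mu,s)=-p\,\E_\mu D\big(\mu(X_o=\cdot\mid X_{B_r\setminus o})\,\big\|\,\gamma(\cdot\mid X)\big)+O(p^2).\]
Letting $p\to0$, we see that the relative entropy vanishes for every $r$.
\end{proof}

\subsection{Sparse sets in local processes}

It is known that entropy inequalities force sparse factor of i.i.d.\ sets to have average degree at most about two; see \cite{CHV}. We need the following form.

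\begin{lemma}\label{lem:sparse}
Let $\delta>0$. Let the vertex set $A$ be a factor of a local process, and suppose that $\alpha=\P(o\in A)$ is small enough in terms of $\delta$ and $d$. Then some of the edges inside $A$ can be oriented at random, jointly invariantly with the process, so that every vertex has at most one outgoing edge and
\[\P(e\text{ is inside $A$ and is not oriented})\leq\delta\alpha.\]
\end{lemma}

\begin{proof}
Let $K$ be the union of the bi-infinite paths in $A$. Its indicator is a local process. Let $x=\P(o\in K)\leq\alpha$ and $y=\P(e\subseteq K)$. If $x>0$, the vertex entropy of $K$ is $x\log(1/x)+O(x)$, and its edge entropy is $(2x-y)\log(1/x)+O(x)$. Fact \ref{fact:count} gives
\[\E[\deg_K(o)-2;\,o\in K]=dy-2x\leq C\alpha/\log(1/\alpha).\]
All degrees in $K$ are at least two, so this bounds the density of the vertices of degree at least three in $K$. Delete the edges at these vertices. Also delete every edge independently with probability $\delta/2$. No bi-infinite path survives in $A$, so every remaining component is finite or has one end. Orient it towards a uniformly chosen vertex or towards the end.
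\end{proof}

\subsection{The Markov chain is isolated}

Let $d_R$ denote the total variation distance of the marginals on $B_R$.

\begin{proposition}\label{prop:isol}
There are $R$ and $0<\varepsilon_0<\min\pi$ with the following property. If $t\leq t_1$, the process $\mu$ is local and $t$-balanced, and $d_R(\mu,\nu^t)\leq\varepsilon_0$, then $\mu=\nu^t$.
\end{proposition}

This resembles the impossibility of robust reconstruction below the Kesten--Stigum bound \cite{JM}. Here, however, messages from different subtrees have no conditional independence. We replace it with Fact \ref{fact:corr} for small messages and with Lemma \ref{lem:sparse} for large ones.

\begin{proof}
In this proof $\varphi(h)=\log(Q_te^h)$. The \emph{inputs} of a directed edge $uv$ are the $b$ directed edges $wu$ with $w\neq v$.

\medskip

\noindent{\bf Step 1: the messages are small.} Positive one-site conditional laws determine those of all finite sets \cite[Theorem 1.33]{Georgii}. So $\mu$ is a Gibbs measure with vertex weights $\pi e^\zeta$ and edge weights $\psi_t$.

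For a directed edge $e=uv$, consider the subtree of $u$ away from $v$. Condition on all colors except those on its levels $0,\dots,n-1$. The conditional law $p_n$ of $X_u$ is proportional to $\pi\,\psi_t(\cdot,X_v)e^{h^n_e}$, where $h^n_e\in\mathcal H$ depends only on level $n$. Since $\psi_t\geq1-t_1$, these messages are uniformly bounded. The sequence $p_n$ is a backward martingale. Hence $h_e^n$ converges to an equivariant function $h_e$ of the colors in the subtree of $u$, and
\begin{equation}\label{eq:fix}
h_e=\zeta+\sum_{e'\text{ input of }e}\varphi(h_{e'}).
\end{equation}

The norm $|h^n_e|$ is comparable to $\|p_n-Q_t(X_v,\cdot)\|$, whose mean is nonincreasing in $n$. So $q:=\E_\mu|h_e|^2\leq C\E_\mu|h_e^R|$. For $\mu=\nu^t$ we have $\zeta=0$, and the right-hand side tends to $0$ as $R\to\infty$, uniformly in $t$, by non-reconstruction. For fixed $R$ it depends continuously on $t$ and on the marginal of $\mu$ on $B_R$. Thus, by choosing first $R$ and then $\varepsilon_0$, we can make $q$ and $|\zeta|$ as small as we like. We will show that $q=0$.

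\medskip

\noindent{\bf Step 2: the means.} Put $\bar h=\E h_e$ and $\bar\varphi=\E\varphi(h_e)$. Given the tail $\sigma$-algebra, the law of $X_o$ is proportional to $\pi\exp(\zeta+\sum_{u\sim o}\varphi(h_{uo}))$. Taking expectations and expanding, we get in $\mathcal H$
\[-\zeta/b=\log(\mu_o/\pi)=\zeta+d\bar\varphi+O(q+|\zeta|^2).\]
Since $d=b+1$, this and \eqref{eq:fix} give $\bar h=\zeta+b\bar\varphi=O(q+|\zeta|^2)$. Also $\bar\varphi=Q_t\bar h+O(q)$, so $\zeta=O(q+|\zeta|^2)$. As $\zeta$ is small,
\begin{equation}\label{eq:mean}
|\zeta|+|\bar h|\leq Cq.
\end{equation}

\noindent{\bf Step 3: the messages live on a sparse set.} Let $\varepsilon>0$. We claim that if $q$ is small enough, then there is an invariant partial orientation with outdegrees at most one such that
\begin{equation}\label{eq:orient}
\P(e\text{ is oriented})\leq\varepsilon,\qquad\E\big[|h_e|^2;\,e\text{ is not oriented}\big]\leq\varepsilon q.
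\end{equation}
Here a directed edge is called oriented if its underlying edge is.

Let $I_j$ be the set of the $b^j$ inputs of $e$ of generation $j$. Iterating \eqref{eq:fix} gives
\[\Big|h_e-Q_t^j\sum_{e'\in I_j}h_{e'}\Big|\leq C_j\Big(|\zeta|+\sum_{e'\in I_1\cup\dots\cup I_j}|h_{e'}|^2\Big).\]
At most $b^{j+i}$ ordered pairs in $I_j$ have their subtrees at distance $2i$. By Fact \ref{fact:corr}, applied in each coordinate,
\[\E\Big|\sum_{e'\in I_j}(h_{e'}-\bar h)\Big|^2\leq b^jq+\sum_{i=1}^jb^{j+i}\cdot2ib^{1-i}q\leq Cj^2b^jq.\]
Let $A$ be the set of vertices within distance $j$ of an edge that carries a message of norm greater than $\eta$. Then $\P(o\in A)\leq C_jq/\eta^2$. If $e$ is not inside $A$, all messages on $I_1\cup\dots\cup I_j$ have norm at most $\eta$. Using \eqref{eq:mean}, we obtain
\[\E\big[|h_e|^2;\,e\not\subseteq A\big]\leq\big(Cj^2t_1^{2j}+C_j\eta^2+C_jq\big)q.\]
Choose $j$ large and then $\eta$ small, so that this is at most $\varepsilon q/2$ for small $q$. Apply Lemma \ref{lem:sparse} to $A$. The messages are bounded, so the unoriented edges inside $A$ contribute at most $\delta C_jq/\eta^2$. Taking $\delta$ small and then $q$ small proves \eqref{eq:orient}.

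\medskip

\noindent{\bf Step 4: upward messages.} Call an oriented directed edge \emph{up} if it agrees with the orientation, and \emph{down} otherwise. For a small $\sigma>0$ let
\[V(h)=\inf\big\{|f|^2+\sigma[g]:\ h=f+g\big\}.\]
On bounded sets $V(h)$ is comparable to $|h|^2$. If $h_i=f_i+g_i$ for $i=1,\dots,b$, then
\[\zeta+\sum_i\varphi(h_i)=\sum_iQ_tf_i+\Big(\zeta+\sum_i\big(\varphi(f_i)-Q_tf_i\big)+\sum_i\big(\varphi(h_i)-\varphi(f_i)\big)\Big).\]
The first sum has squared norm at most $t_1^2\sum|f_i|^2$. By \eqref{eq:birk}, the expression in parentheses has oscillation at most $[\zeta]+C\sum|f_i|^2+\tau_1\sum[g_i]$. Fix $\sigma$ such that $\lambda=\max(t_1^2+C\sigma,\tau_1)<1$. Then
\[V(h_e)\leq\sigma[\zeta]+\lambda\sum_{e'\text{ input of }e}V(h_{e'}).\]

At most one up edge leaves $o$, and if there is one, then none of its inputs is down. Sum the last inequality over the up edges leaving $o$ and take expectations. By invariance,
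\[\E[V(h_e);\,e\text{ up}]\leq\sigma[\zeta]\,\P(e\text{ up})+\lambda\,\E[V(h_e);\,e\text{ not down}].\]
Put $z_e=|h_e|\mathbf 1\{e\text{ is not down}\}$. With \eqref{eq:mean} and \eqref{eq:orient}, we conclude that $\E z_e^2\leq C\varepsilon q$.

\medskip

\noindent{\bf Step 5: all messages.} Every directed edge has at most one down input. Follow these inputs for $\ell$ generations, or until there is none. Since $\varphi$ is Lipschitz and $\varphi(0)=0$, equation \eqref{eq:fix} gives
\[|h_e|\leq\max_{e'\in I_\ell}|\varphi^{\circ\ell}(h_{e'})|+C_\ell\Big(|\zeta|+\sum_{e'\in I_1\cup\dots\cup I_\ell}z_{e'}\Big).\]
The iterate is $\varphi^{\circ\ell}(h)=\log(Q_t^\ell e^h)$. For bounded $h$ its norm is at most $C(t_1/\sqrt b)^\ell|h|$, with $C$ independent of $\ell$. Also $\E\max_{e'\in I_\ell}|h_{e'}|^2\leq b^\ell q$. Taking $L^2$ norms, we get
\[\sqrt q\leq\big(Ct_1^\ell+C_\ell\sqrt\varepsilon+C_\ell\sqrt q\big)\sqrt q.\]
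Choose $\ell$ large, then $\varepsilon$ small, and finally $R$ and $\varepsilon_0$ so that $q$ is small enough. The factor in parentheses is then less than $1$, so $q=0$. By \eqref{eq:mean}, also $\zeta=0$. With zero field and zero messages, the law of every ball given the tail is its law under $\nu^t$. Hence $\mu=\nu^t$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

Let $\mathcal N_t$ be the set of $(\mu,s)\in\mathcal A$ with $d_R(\mu,\nu^t)\leq\varepsilon_0$. We first show that $\mathcal F_t$ is bounded away from zero on the part of $\mathcal N_t$ where $d_R(\mu,\nu^t)=\varepsilon_0$. A zero of $\mathcal F_t$ is a global minimum on $\mathcal A$. By Lemma \ref{lem:gibbs} and Proposition \ref{prop:isol}, any zero in $\mathcal N_t$ has $\mu=\nu^t$. So by compactness there is $c>0$ such that
\begin{equation}\label{eq:barrier}
\mathcal F_t(\mu,s)\geq c\qquad\text{if }t\leq t_1,\ (\mu,s)\in\mathcal A\text{ and }d_R(\mu,\nu^t)=\varepsilon_0.
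\end{equation}

The process $\nu^0$ is i.i.d., so $(\nu^0,H(\pi))\in\mathcal A$, and $\mathcal F_0$ vanishes at this pair. Divide $[0,t_1]$ into $N$ equal steps, with $N$ large. Let $t<t'$ be consecutive division points, and suppose that $(\nu^t,s)\in\mathcal A$. This pair lies in $\mathcal N_{t'}$, and
\[\mathcal F_{t'}(\nu^t,s)=\mathcal F_t(\nu^t,s)+\tfrac d2D(\nu^t_e\|\nu^{t'}_e)\leq\mathcal F_t(\nu^t,s)+C/N^2.\]
If this is less than $c$, then by \eqref{eq:barrier} a minimizer of $\mathcal F_{t'}$ on $\mathcal N_{t'}$ is a local minimum on $\mathcal A$. By Lemma \ref{lem:gibbs} and Proposition \ref{prop:isol}, it has the form $(\nu^{t'},s')$.

The total increase over all steps is at most $C/N<c$, so the induction reaches $t_1$. We obtain $(\nu^{t_1},s)\in\mathcal A$ with $0\leq\Sigma(\nu^{t_1})-s\leq C/N$. Let $N\to\infty$ and then $t_1\to1$. Since $\mathcal A$ is closed, $(\nu_Q,\Sigma(\nu_Q))\in\mathcal A$. \hfill$\square$

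\subsection{Consequences for large girth graphs}

By Theorem \ref{thm:local}, the local statistics of a non-reconstructible chain can be approximated on every $d$-regular graph of large enough girth. The theorem is sharp whenever the Kesten--Stigum bound is. Indeed, an eigenfunction of $Q$ has correlation $\pm\varrho^k$ at distance $k$, so $\nu_Q$ is not local if $b\varrho^2>1$; this was observed in \cite{BSV} and also follows from Fact \ref{fact:corr}. For example, the preprint \cite{OAPotts} shows that the ferromagnetic four-state Potts chain is non-reconstructible exactly when $b\varrho^2\leq1$. By that result, this chain is local exactly when $\varrho\leq1/\sqrt{d-1}$.

We finish with a model for which the Kesten--Stigum bound is far from sharp.

\begin{corollary}
Every $d$-regular graph whose girth is large enough in terms of $d$ has independence ratio at least
\[\frac{\log d+\log\log d-\log\log\log d-O(1)}{d}\qquad(d\to\infty).\]
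Independent sets of this density are produced by block factors.
\end{corollary}

\begin{proof}
The hard-core chain on $\{0,1\}$ has $Q(1,1)=0$, $Q(0,1)=w/(1+w)$ and $\pi(1)=w/(1+2w)$. Bhatnagar, Sly and Tetali \cite[Theorem 1 and (2)]{BST} proved that it is non-reconstructible for
\[w\leq\big(\log d+\log\log d-\log\log\log d-\log2+\log\log2-o(1)\big)/d.\]
Approximate this chain by a block factor, using Theorem \ref{thm:local}. Remove both endpoints of every edge colored $(1,1)$. This costs an arbitrarily small density and leaves an independent set.
\end{proof}

The general bounds of Shearer \cite{Shearer} and of Lauer and Wormald \cite{LW} have the form $(\log d+O(1))/d$. By a theorem of Rahman and Vir\'ag \cite{RV}, no local algorithm can improve the leading term $\log d/d$.

\end{document}
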